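# Overconvergent $(\varphi,\mathcal O_K^\times)$-modules for all $p$-adic Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite extension $K/\mathbf Q_p$ we prove a Cherbonnier–Colmez theorem in $[K:\mathbf Q_p]$ variables, over a Robba ring built from the Iwasawa algebra of $\mathcal O_K$. This answers a question of Du. It also gives a category of multivariable $(\varphi,\mathcal O_K^\times)$-modules equivalent to the $G_K$-equivariant vector bundles on the Fargues–Fontaine curve. We then answer a question of Steingart by showing that Berger's multivariable Lubin–Tate ring cannot play this role: it misses an irreducible three-dimensional Galois representation.

## 1. Introduction

Let $K/\mathbf Q_p$ have degree $d=ef$ and residue field $k$ of order $q=p^f$. Put $\Gamma=\mathcal O_K^\times$. For $K=\mathbf Q_p$, every Galois representation has a $(\varphi,\Gamma)$-module over the Robba ring [CC]. The $p$-adic Langlands programme motivates the search for such a theory for general $K$.

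In one Lubin–Tate variable, overconvergence holds for $K$-analytic representations [Be16] and fails in general [FX]. For arbitrary representations there are modules over the much larger ring of pro-analytic periods [Be16], and an integral theory over complete local rings [Ki]. Two rings of Laurent series in $d$ variables have been proposed, both for unramified $K$.

* **The Lubin–Tate polydisc.** Following a suggestion of Kisin and Ren [KR], Berger [Be13] defined a Robba ring $\mathcal S$ and showed that crystalline representations come from it. It was expected to serve for all representations (see [Tak]). Steingart [St] defines a functor from its modules to $G_K$-bundles on the Fargues–Fontaine curve and asks whether it is essentially surjective. He also asks for a category of multivariable modules equivalent to $G_K$-bundles.
* **The Iwasawa algebra of $\mathcal O_K$.** Breuil, Herzig, Hu, Morra and Schraen [BHHMS] attach to mod $p$ Galois representations the modules that they conjecture to arise from representations of $\mathrm{GL}_2(K)$. Du lifted these to characteristic zero [Du25] and asked whether they are overconvergent [Du26]. He proved perfectoid overconvergence and full faithfulness of base change from the overconvergent ring. For $K\ne\mathbf Q_p$, his only overconvergent examples are unramified characters.

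In §2 we define, for any $K$, Laurent series rings $\mathbf A^\dagger\subset\mathbf A$ and a Robba ring $\mathcal R\supset\mathbf A^\dagger$. They contain $W(k)[[\mathcal O_K]]$. For unramified $K$ the first two are Du's rings. Let $\tilde A$ be the completed perfection of $\mathbf A/p$.

**Theorem A.** *For every $K$, base change gives equivalences*

1. *between étale $(\varphi,\Gamma)$-modules over $\mathbf A^\dagger$, over $\mathbf A$, and over $W(\tilde A)$;*
2. *between $(\varphi,\Gamma)$-modules over $\mathcal R$ and $\Gamma$-equivariant vector bundles on the relative Fargues–Fontaine curve of $\tilde A$.*

*The same holds for $\varphi_q=\varphi^f$. In particular, Du's modules attached to Galois lattices are all overconvergent.*

**Theorem B.** *For every $K$ there is an exact, rank-preserving tensor equivalence $D$ from $G_K$-bundles to the full subcategory of admissible $(\varphi,\Gamma)$-modules over $\mathcal R$, defined in §4. For a lattice $T$ in a Galois representation $V$, we have $D(V)=\mathcal R\otimes D^\dagger(T)$ with $D^\dagger(T)$ étale over $\mathbf A^\dagger$.*

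Bundles with coefficients in a finite extension $E/\mathbf Q_p$ are bundles with an $E$-action. So Theorem B covers the $E$-$B$-pairs and $\mathbf B_e$-tuples of [St].

**Theorem C.** *Let $F\neq\mathbf Q_p$ be unramified. There is an irreducible three-dimensional $F$-linear representation $V$ of $G_F$ for which no $(\varphi_q,\Gamma)$-module $M$ over $\mathcal S$ admits an equivariant isomorphism*
$$\widetilde{\mathbf B}^\dagger_{\rm rig}[1/t]\otimes_{\mathcal S}M\simeq \widetilde{\mathbf B}^\dagger_{\rm rig}[1/t]\otimes_FV. \tag{1}$$
*Thus Steingart's functor is not essentially surjective. It is also not full.*

Theorem A uses Tate–Sen approximation as in [CC, BC], with Lemma 3 replacing the invertibility of a single $\gamma-1$. The geometry in Theorem B is modelled on [Fa, BHHMS]. Theorem C rests on an analogue of the Hartogs–Levi extension theorem of complex analysis.

### Conventions and standard facts

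Put $C=\mathbf C_p$, $W=W(k)$ and $K_0=W[1/p]$. Intervals $I$ are compact with positive rational endpoints. For a perfectoid Tate $\mathbf F_p$-algebra $S$ with spectral valuation $v$, put
$$v_r\Big(\sum p^n[x_n]\Big)=\inf_n\,(n+rv(x_n)),\qquad v_I=\min_{r\in I}v_r .$$
Let $B^I(S)$ be the $v_I$-completion of the ring of such sums with $n\gg-\infty$ and bounded $x_n$. Put $B(S)=\varprojlim B^I(S)$ and $B^I=B^I(C^\flat)$. Define $W^r(S)\subset W(S)$ by $n+rv(x_n)\to\infty$, and let $W^\dagger(S)=\bigcup_rW^r(S)$.

Let $R^I$ be a system of rings with maps $\varphi:R^I\to R^{I/p}$ and an action of a group $G$. A *$(\varphi,G)$-module* is a germ at $r=0$ of compatible finite projective $R^I$-modules $M^I$, with isomorphisms $\varphi^*M^I\simeq M^{I/p}$ and a commuting continuous semilinear $G$-action. This is the usual vector bundle description of modules over a Robba ring. For $R^I=B^I(S)$ we obtain equivariant bundles on the Fargues–Fontaine curve of $S$.

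An *étale* module over an integral ring is a finite projective module with $\varphi^*M\simeq M$. Over $\mathbf A$ and $W(\tilde A)$, the $\Gamma$-action must be continuous for the weak topology. Over $\mathbf A^\dagger=\bigcup\mathbf A^r$, it must come from a continuous action over some $\mathbf A^r$.

We use the following facts.

* **(F1)** Étale $\varphi$-modules over $W^\dagger(S)$ and over $W(S)$ are equivalent to $\mathbf Z_p$-local systems on $\operatorname{Spec}S$. Local systems are unchanged by completed perfection [KL, Thm. 8.5.3]. The same equivalence holds over a flat $p$-complete lift, with Frobenius, of a normal domain [Ka, Prop. 4.1.1]. There are identical statements for $\varphi_q$ and $W$-local systems.
* **(F2)** The rings $B^I(S)$ and their finite projective modules satisfy v-descent [FS, Prop. II.2.1].
* **(F3)** The map $x\mapsto\log[x]$ identifies $1+S^{\circ\circ}$ with $B(S)^{\varphi=p}$. For $S$ over $k$ and a uniformizer $\varpi$ of $K$, the map
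$$y\mapsto\ell_\varpi(y)=\sum_{n\in\mathbf Z}\varpi^n[y^{q^{-n}}]$$
identifies $S^{\circ\circ}$ with $(K\otimes_{K_0}B(S))^{\varphi_q=\varpi}$. The resulting $\Gamma$-action on $k((y^{1/p^\infty}))$ is the Galois action on the tilted Lubin–Tate extension. If $S$ is an algebraically closed field, each untilt over $K$ is a zero of a nonzero $\ell_\varpi(y)$, whose zeros are simple and form one $\varphi_q$-orbit. See [FF] and [FS, §II.2].

## 2. The rings

Let $\Lambda=W[[\mathcal O_K]]$, with group elements written $\varepsilon^a$. Put $\gamma(\varepsilon^a)=\varepsilon^{\gamma a}$ and $\varphi(\varepsilon^a)=\varepsilon^{pa}$, with $\varphi$ acting by Frobenius on $W$.

Choose a uniformizer $\pi$, equal to $p$ if $e=1$, and an $\mathbf F_p$-basis $(\zeta_i)$ of $k$. Let $\mathfrak d$ generate the different. Let $(b_{ij})$ be the basis of $\mathcal O_K$ dual to $([\zeta_i]\pi^j)_{0\le j<e}$ under $\operatorname{Tr}(xy/\mathfrak d)$. Define $x_{ij}\in\Lambda$ by $\mathrm{AH}(x_{ij})=\varepsilon^{b_{ij}}$, where $\mathrm{AH}$ is the Artin–Hasse exponential. Set
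$$Y_{l,j}=\sum_i[\zeta_i^{p^{-l}}]\,x_{ij}\quad(l\in\mathbf Z/f),\qquad \tau=\sum_{i,j}[\zeta_i]\pi^j\log\varepsilon^{b_{ij}}.$$
Then $\Lambda=W[[Y_{l,j}]]$. We have $\varphi_q\tau=q\tau$, and duality of the bases gives $\gamma(\tau)=\gamma\cdot\tau$.

Choose positive integers $w_0,\dots,w_{e-1}$ such that the sequence
$$a_{j-en}=p^nw_j\qquad(0\le j<e,\ n\in\mathbf Z)$$
is strictly convex. This is possible: approximate $w_j=p^{-j/e}$ by rationals and rescale. Take $w_0=1$ if $e=1$. Put
$$\Phi(r)=\min_m\,(m/e+ra_m),\qquad s_m=\frac1{e(a_m-a_{m+1})}.$$
For $s_{m-1}<r<s_m$ the minimum is attained only at $m$.

Give $Y_{l,j}$ weight $w_j$, and let $w(\alpha)$ be the weight of the monomial $Y^\alpha$. For radii $r<1/\max w_j$ define
$$\mathcal R^I=\Big\{\sum_{\alpha\in\mathbf Z^d}c_\alpha Y^\alpha:\ c_\alpha\in K_0,\ v(c_\alpha)+rw(\alpha)\to\infty\text{ for }r\in I\Big\}.$$
Define $\mathbf A^r$ in the same way, with $c_\alpha\in W$ and the single radius $r$. These rings carry Gauss valuations $v_r$. The system $(\mathcal R^I)$ is our Robba ring $\mathcal R$. Let $\mathbf A$ be the $p$-adic completion of $\mathbf A^\dagger=\bigcup\mathbf A^r$. The ring $A=\mathbf A/p$ is a regular affinoid domain with multiplicative valuation $v(\bar Y^\alpha)=w(\alpha)$.

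If $e=1$, these rings depend only on the lines spanned by the linear parts of the coordinates modulo $p$. Those are the $f$ eigenlines of $\Gamma$, as in [Du26, §2]. Hence $\mathcal O_E\otimes_W\mathbf A^{(\dagger)}$ is Du's $A^{(\dagger)}_{\mathrm{mv},E}$.

We map $\Lambda$ to Witt vectors by sending each $\varepsilon^a$ to a Teichmüller element.

**Lemma 1.** *Let $z:k[[\mathcal O_K]]\to\mathcal O_L$ be continuous, with $L$ a perfectoid field. Then $v(\bar Y_{l,j}(z))=w_j$ for all $l,j$ if and only if $v_r(\tau(z))=\Phi(r)$ for all $r>0$.*

*Proof.* Taking logarithms in $[\mathrm{AH}(x)]=\lim \mathrm{AH}([x^{p^{-n}}])^{p^n}$ gives $\log[\mathrm{AH}(x)]=\sum_{n\in\mathbf Z}p^{-n}[x^{p^n}]$. Therefore
$$\tau=\sum_{n,j}\pi^jp^{-n}\big([\bar Y_{n,j}^{p^n}]+ph_{n,j}\big),\qquad v_r(h_{n,j})\ge rp^n\min_lv(\bar Y_{l,j}). \tag{2}$$
Put $\lambda=\min v(\bar Y_{l,j}(z))/w_j$, which we may assume finite. Let $m=j-en$ and $s_{m-1}<\lambda r<s_m$. By (2), $v_r(\tau(z))\ge\Phi(\lambda r)$, with equality exactly when $v(\bar Y_{n,j}(z))=\lambda w_j$. Equality holds for at least one $m$. Since $\Phi$ is continuous and strictly increasing, both implications follow. ∎

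Let $Y$ be one of the coordinates. By Lemma 1, $\gamma(\bar Y)$ and $\bar Y$ have the same valuation at every Berkovich point of $A$. So $\gamma(\bar Y)$ is a unit whose leading form is a monomial of the same weight. As $rw_j<1$, it follows that $\Gamma$ acts isometrically on $\mathcal R^I$ and $\mathbf A^r$. Similarly $\varphi(Y)\equiv Y^p \pmod p$ gives maps $\varphi:\mathcal R^I\to\mathcal R^{I/p}$ and $\mathbf A^r\to\mathbf A^{r/p}$.

Let $(R,\tilde R)$ denote either $(\mathcal R^I,B^I(\tilde A))$ or $(\mathbf A^r,W^r(\tilde A))$, with norm $|\cdot|$. Teichmüller lifting is additive up to an error whose $v_r$ is larger by at least $1$. Hence the $[\bar Y]^\alpha$, for $\alpha\in\mathbf Z[1/p]^d$, form an orthogonal topological basis of $\tilde R$ over $K_0$ or $W$. Since $|Y/[\bar Y]-1|<1$, the map $R\to\tilde R$ is isometric. Note that $\varepsilon^a\in\tilde R$ makes sense for all $a\in K$.

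**Lemma 2.** *Every $x\in\tilde R$ is uniquely a sum $\sum_{a\in K/\mathcal O_K}x_a\varepsilon^a$ with $x_a\in R$ tending to $0$. The norm $\|x\|=\max|x_a|$ is equivalent to $|x|$.*

*Proof.* The ring $\Lambda_n=W[[p^{-n}\mathcal O_K]]$ has two bases over $\Lambda$. One consists of the $\varepsilon^a$. The other consists of the monomials $(\varphi^{-n}Y)^l$ with $0\le l_i<p^n$.

The latter have leading terms $[\bar Y]^{l/p^n}$. So for each $v_r$ they are orthogonal over $R$, with valuations in $[0,d]$. Changing basis gives $|x|\le\|x\|\le p^d|x|$ on $R\cdot\Lambda_n$, uniformly in $n$.

The closure of $\bigcup R\cdot\Lambda_n$ contains all $[\bar Y^{1/p^m}]$, by the limit formula for Teichmüller lifts. It contains $[\bar Y]^{-1}$ by a geometric series. Hence it is $\tilde R$. ∎

The norm $\|\cdot\|$ is submultiplicative and $\Gamma$-invariant. Write $\tilde R=R_m\oplus X_m$, according as $a\in p^{-m}\mathcal O_K$ or not. Then $R_m$ is a ring, $X_m$ is an $R_m$-module, and both are $\Gamma$-stable. Moreover $\varphi^m$ maps $R_m$ into $\mathcal R^{I/p^m}$ or $\mathbf A^{r/p^m}$.

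## 3. Proof of Theorem A

Let $\Gamma_m=1+p^m\mathcal O_K$, with topological generators $\gamma_1,\dots,\gamma_d$ depending on $m\ge2$.

**Lemma 3.** *There is a constant $c$ with the following property. For every $\eta>0$ and all large $m$, there are additive operators $S_j$ on $X_m$ such that*
$$\|S_j\|\le c,\qquad\|S_j\gamma_l-\gamma_lS_j\|\le\eta,\qquad\Big\|\sum_jS_j(\gamma_j-1)-1\Big\|\le\eta .$$
*In particular, for large $m$ and $x\in X_m$,*
$$\|x\|\le c\max_j\|(\gamma_j-1)x\|. \tag{3}$$

*Proof.* For $b\in p^m\mathcal O_K$ and $\gamma\in\Gamma_m$, both $\varepsilon^b-1$ and $\gamma Y-Y$ lie in $\mathfrak m_\Lambda^m$. So there are numbers $\eta_m\to0$ bounding $|\varepsilon^b-1|$ and the operator norm of $\gamma-1$ on $R$.

The augmentation ideal of $\Lambda$ contains a unit of $R$. We may therefore fix a relation
$$1=\sum_iy_i(\varepsilon^{b_i}-1),\qquad y_i\in R,\quad b_i\in\mathcal O_K .$$
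Put $c=\max|y_i|$.

The module $X_m$ is the completed orthogonal sum of blocks indexed by the $\Gamma_m$-orbits of classes $a\notin p^{-m}\mathcal O_K$. We define $S_j$ on the block of $a$. Since $1+b_i/a\in\Gamma_m$, we can choose a finite product $\delta_i$ of the $\gamma_j$ with
$$(\delta_i-1)a\equiv b_i\pmod{p^m}.$$
The same congruence holds for every $a'\in\Gamma_ma$. We have
$$\delta_i(x\varepsilon^{a'})=\delta_i(x)\,\varepsilon^{(\delta_i-1)a'}\varepsilon^{a'}.$$
Thus, on the whole block, $\delta_i$ differs from multiplication by $\varepsilon^{b_i}$ by an operator of norm at most $\eta_m$.

Write $\delta_i-1=\sum_j\lambda_{ij}(\gamma_j-1)$ with $\lambda_{ij}\in\mathbf Z[\Gamma_m]$, and set $S_j=\sum_iy_i\lambda_{ij}$. Then $\|S_j\|\le c$, and $\sum S_j(\gamma_j-1)=\sum y_i(\delta_i-1)$ is within $c\eta_m$ of $1$. Finally, since $\Gamma$ is abelian,
$$\gamma_lS_j-S_j\gamma_l=\sum_i(\gamma_l(y_i)-y_i)\lambda_{ij}\gamma_l$$
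has norm at most $c\eta_m$. ∎

**Proposition 4.** *A finite projective $\tilde R$-module with continuous semilinear $\Gamma$-action descends, with its action, to some $R_m$. An equivariant map between the base changes of two such descents is defined over some $R_{m'}$.*

*Proof.* Idempotent matrices can be approximated by idempotents over $\bigcup R_n$, and close idempotents are conjugate. So we may write the module as $\Pi\tilde R^h$, with $\Pi$ an idempotent over some $R_n$. The action is $x\mapsto G_\gamma\gamma(x)$, where
$$G_\gamma=\Pi G_\gamma\gamma(\Pi),\qquad G_{\gamma\delta}=G_\gamma\gamma(G_\delta),\qquad G_1=\Pi.$$
Implied constants below depend only on $c$ and $\|\Pi\|$. Fix a sufficiently small $\eta$. Choose $m\ge n$ so that Lemma 3 applies and $\|G_\gamma-\Pi\|,\|\gamma\Pi-\Pi\|\le\eta$ on $\Gamma_m$.

Write $G_{\gamma_j}=G_j'+G_j''$ according to $R_m\oplus X_m$, and let $\beta=\max\|G_j''\|\le\eta$. Project the identity $G_{\gamma_i}\gamma_i(G_{\gamma_j})=G_{\gamma_j}\gamma_j(G_{\gamma_i})$ to $X_m$. This gives
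$$(\gamma_i-1)G_j''-(\gamma_j-1)G_i''=O(\eta\beta).$$
By Lemma 3, the matrix $H=-\Pi\big(\sum_iS_iG_i''\big)\Pi$ satisfies
$$H=O(\beta),\qquad(\gamma_j-1)H=-G_j''+O(\eta\beta).$$
The matrix $1+H$ commutes with $\Pi$, and
$$(1+H)^{-1}G_{\gamma_j}\gamma_j(1+H)=G_j'+O(\eta\beta).$$
This conjugation at least halves $\beta$ and preserves $\|G_{\gamma_j}-\Pi\|\le\eta$. Iterating, we may assume that all $G_{\gamma_j}$ have entries in $R_m$.

Now let $\gamma\in\Gamma$ be arbitrary, and let $Z$ be the $X_m$-part of $G_\gamma$. Commutativity gives $G_{\gamma_j}\gamma_j(Z)=Z\gamma(G_{\gamma_j})$. Hence $(\gamma_j-1)Z=O(\eta\|Z\|)$, and $Z=0$ by (3). The same estimate kills the $X_{m'}$-part of the matrix of an equivariant map once $m'$ is large. ∎

*Proof of Theorem A.* We treat $\varphi$; the proof for $\varphi_q$ is the same.

**Part 2.** On either side, a $(\varphi,\Gamma)$-module is given by a $\Gamma$-module over $I=[r/p,r]$, for small $r$, with a Frobenius identification of its two ends. By Proposition 4 these data descend to level $m$ for some $m$. Their pullback by $\varphi^m$ is defined over $\mathcal R^{I/p^m}$ and describes the same bundle. Likewise a morphism is defined at some level $m$. It commutes with Frobenius, so it is identified with its pullback by $\varphi^m$, which is defined over $\mathcal R$.

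**Part 1.** By (F1), an étale $(\varphi,\Gamma)$-module over $W(\tilde A)$ descends to $W^\dagger(\tilde A)$, with its abstract $\Gamma$-action. We must check continuity over some $W^r(\tilde A)$.

Keep the notation $\Pi,G_\gamma$. Let $P,Q$ represent the linearized Frobenius and its inverse, and choose $r$ so that $\Pi,P,Q$ are defined over $W^r(\tilde A)$. Then $\varphi(G_\gamma)=QG_\gamma\gamma(P)$. For $\rho\le r$ we have $v_\rho\ge(\rho/r)v_r$ on Witt vectors. Consequently
$$v_{p\rho}(G_\gamma)\ge v_\rho(G_\gamma)-c'\rho,$$
with $c'\ge0$ independent of $\gamma$ and $\rho$. Since $\liminf_{\rho\to0}v_\rho(G_\gamma)\ge0$, iteration gives $v_{pr}(G_\gamma)\ge-2c'r$. On a $v_{pr}$-bounded set, the tails of the Teichmüller expansions are uniformly small for $v_r$. Weak continuity therefore implies $v_r$-continuity.

The argument of Part 2 now shows that base change from $\mathbf A^\dagger$ to $W(\tilde A)$ is an equivalence. Base change from $\mathbf A$ to $W(\tilde A)$ is fully faithful by (F1). So all three categories are equivalent.

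Finally, let $M$ be a free étale $(\varphi_q,\Gamma)$-module over $\mathcal O_E\otimes_W\mathbf A$. Its descent $M^\dagger$ inherits the $\mathcal O_E$-action, and $M^\dagger/p=M/p$. Since $p$ lies in the Jacobson radical of $\mathbf A^\dagger$, a basis modulo $p$ lifts to a basis of $M^\dagger$ over $\mathcal O_E\otimes_W\mathbf A^\dagger$. This answers Du's question. ∎

## 4. Proof of Theorem B

Put $s=s_0$ and $U=\operatorname{Spa}(\tilde A,\tilde A^\circ)$.

**Lemma 5.** *The ring $(K\otimes_{K_0}B^{[s,s]}(\tilde A))/(\tau)$ is an untilt of $\tilde A$ over $K$.*

*Proof.* At radius $s$, exactly the terms $m=0,1$ of (2) dominate. So, up to a unit, $\tau$ equals $g=\xi_0+h$. Here $\xi_0=\pi+[y]$, the element $y$ is a monomial with $sv(y)=1/e$, and $\delta=v_s(h)-1/e$ is positive.

Any $h'$ with $v_s(h')\ge0$ can be written $b\xi_0+\rho'$, with $v_s(b\xi_0)\ge v_s(h')$ and $\rho'$ a convergent sum of terms $\pm[x]$ of valuation at least $v_s(h')$. To see this, replace each term $\pi^n[x]$ by $(-1)^n[xy^n]$.

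Suppose $g=u(\xi_0+\rho)+h'$, starting from $u=1$ and $\rho=0$. Replace $(u,\rho)$ by $(u+b,\rho+\rho')$. The new error is $(1-u)\rho'-b(\rho+\rho')$, whose valuation is at least $v_s(h')+\delta$. In the limit, $g$ is a unit times $\xi=\pi+[y]+\rho$.

The element $\xi\in\mathcal O_K\otimes_WW(\tilde A^\circ)$ is primitive of degree one. Its reduction modulo $\pi$ has valuation $v(y)$ at every point. So it defines an untilt over $K$, located at radius $s$. ∎

Since $\gamma(\tau)=\gamma\cdot\tau$, we obtain a $\Gamma$-invariant map $U\to\operatorname{Spd}K$. The space
$$U_C=U\times_{\operatorname{Spd}K}\operatorname{Spd}C$$
is affinoid perfectoid and is a pro-étale $G_K$-torsor over $U$. Put $\mathbb B^I=B^I(\mathcal O(U_C))$. This ring has commuting continuous actions of $\Gamma$ and $G_K$. It contains $B^I$, where $C^\flat$ is normalized by $v(p^\flat)=1/s$. By (F2), $(\mathbb B^I)^{G_K}=B^I(\tilde A)$.

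**Proposition 6.** $(\mathbb B^I)^\Gamma=B^I$.

*Proof.* **Step 1: a torus covering $U_C$ modulo $\Gamma$.** Choose uniformizers $\varpi_0,\dots,\varpi_{d-1}$ with product $q$, and write $\ell_i=\ell_{\varpi_i}$. Suppose that
$$(1-1/q)\,v(y_i)=a_i-a_{i+1}\qquad(0\le i<d). \tag{4}$$
The function $r\mapsto v_r(\ell_i(y_i))$ has its breaks at the points $s_{i+nd}$, with the same changes of slope as $\Phi$. Also $\sum v(y_i)=a_0$. Comparing on $[s_{-1},s_0]$ gives $v_r(\prod\ell_i(y_i))=\Phi(r)$ for all $r$.

Choose $y_0\in C^\flat$ such that $\ell_0(y_0)\ne0$ vanishes at the untilt $C$. Replacing $y_0$ by some $y_0^{q^n}$, we may assume (4) for $i=0$. Let $S$ be the perfectoid torus over $C^\flat$ with coordinates $y_1,\dots,y_{d-1}$ of the valuations (4).

By (F3), continuous characters $\mathcal O_K\to1+S^{\circ\circ}$ correspond, through the value of $\tau$, to elements of
$$(K\otimes_{\mathbf Q_p}B(S))^{\varphi=p}=(K\otimes_{K_0}B(S))^{\varphi_q=q}.$$
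By Lemma 1, the product $\prod\ell_i(y_i)$ therefore defines a map $\operatorname{Spa}S\to U$. Its zero at radius $s$ is the untilt induced from $C$, so the map lifts to $U_C$. The lift is equivariant for the product map $\Gamma^{d-1}\to\Gamma$.

Let $z$ be a geometric point of $U_C$ of rank one. By the theory of Newton polygons [FF], $\tau(z)$ has a zero at each radius $s_i$. For $1\le i<d$, choose $y_i$ satisfying (4) such that $\ell_i(y_i)$ vanishes there. Then $\tau(z)/\prod\ell_i(y_i)$ is holomorphic and $\varphi_q$-invariant, so it lies in $K$. Its valuation is $0$. Thus $z$ is a $\Gamma$-translate of a point of the torus. It follows that restriction gives an injection
$$(\mathbb B^I)^\Gamma\hookrightarrow B^I(S)^{\Gamma^{d-1}}.$$

**Step 2: elements of $(B^{[r,r]})^{G_K}$ are algebraic over $\mathbf Q_p$.** By taking symmetric functions of conjugates, it suffices to treat $K=\mathbf Q_p$. Then $\tilde A$ is the tilted cyclotomic field, and the invariants lie in $B^{[r,r]}(\tilde A)$ by (F2). Using Frobenius, assume $r$ is small. By (3), an invariant lies in some $R_m$. Its image under $\varphi^m$ is a $\mathbf Z_p^\times$-invariant Laurent series. Differentiating the action shows that it is constant.

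**Step 3: invariants on the torus.** An element of $B^I(S)$ is a series $\sum b_\alpha[y]^\alpha$ with $b_\alpha\in B^I$. Specialize an invariant series at an untilt $C'$ of $C^\flat$ with radius in $I$. The result lies in
$$C'\,\widehat\otimes_{K_0}\ \widehat{\bigotimes}_{i\ge1}B^{[r_i,r_i]}\big(k((y_i^{1/p^\infty}))\big)$$
for suitable $r_i$. This ring is a domain. Invariants can be computed factor by factor, using orthonormal bases over $K_0$. By (F3) and Step 2, the invariants of each factor are algebraic over $K_0$, hence lie in $C'$. So the specialization is constant.

Thus $b_\alpha$, for $\alpha\ne0$, vanishes at infinitely many maximal ideals of the principal ideal domain $B^I$. It is therefore zero. ∎

**Definition.** A $(\varphi,\Gamma)$-module $M$ over $\mathcal R$ is *admissible* if $\mathbb B^I\otimes_{\mathcal R^I}M^I$ has a $\Gamma$-invariant basis for all $I$ near $0$.

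*Proof of Theorem B.* Let $\mathcal E$ be a $G_K$-bundle. By (F2), the modules $(\mathbb B^I\otimes_{B^I}\mathcal E^I)^{G_K}$ form a $\Gamma$-equivariant bundle on the curve of $\tilde A$. Let $D(\mathcal E)$ be its descent to $\mathcal R$, given by Theorem A. Then
$$\mathbb B^I\otimes_{\mathcal R^I}D(\mathcal E)^I\simeq\mathbb B^I\otimes_{B^I}\mathcal E^I,$$
compatibly with $\varphi$, $\Gamma$ and $G_K$. The functor $D$ preserves ranks and tensor products. It is exact by (F2) and because $\mathcal R^I$ is a direct summand of $B^I(\tilde A)$. Since $\mathcal E^I$ is free, $D(\mathcal E)$ is admissible.

Conversely, let $M$ be admissible. By Proposition 6, the modules $(\mathbb B^I\otimes M^I)^\Gamma$ are free over $B^I$ and have base change $\mathbb B^I\otimes M^I$. They form a $G_K$-bundle. Taking invariants under $\Gamma$ and under $G_K$ shows that the two constructions are quasi-inverse.

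For a lattice $T$, let $D^\dagger(T)$ be the descent to $\mathbf A^\dagger$ of $(W(\mathcal O(U_C))\otimes T)^{G_K}$. By (F1), its comparison isomorphism with $T$ is defined over $W^\dagger(\mathcal O(U_C))$. Extending scalars to $\mathbb B^I$ gives $\mathcal R\otimes D^\dagger(T)=D(V)$. ∎

## 5. Berger's ring

From now on $F$ is unramified of degree $f\ge2$, with Frobenius $\sigma$, and $\Gamma=\mathcal O_F^\times$. Take the Lubin–Tate group with $[p](T)=pT+T^q$. Let $\chi$ be its character and $H=\ker\chi$. A torsion point $\pi_n$ of order $p^n$ has valuation $\rho_n=1/(q^{n-1}(q-1))$.

Berger's ring $\mathcal S^I$ is the ring of functions, over $F$, on
$$\Omega^I=\{(T_0,\dots,T_{f-1}):\ v(T_j)=p^jr\text{ for all }j,\text{ for some }r\in I\}.$$
The actions are $\varphi_qT_j=[p](T_j)$ and $\gamma T_j=[\sigma^j\gamma](T_j)$. Let $u\in W(\mathcal O_{C^\flat})$ be the Lubin–Tate period, and normalize $v(\bar u)=1$. Then $\iota(T_j)=\varphi^j(u)$ defines an equivariant map $\mathcal S^I\to B^I$. Following [Be13], we allow modules over $\mathcal S$ to be merely coherent. We read (1) as a compatible family of isomorphisms over $B^I[1/t]$, for $I$ near $0$.

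Put $t_j=\log_{\rm LT}T_j$ and $t=\prod t_j$. The zeros of $t_j$ lie at the radii $r=\rho_n/p^j$. So the divisor $t=0$ is smooth, with disjoint components. Differentiating the $\Gamma$-action on a module gives commuting operators $\nabla_j$, with $\gamma=\exp(\sum\log(\sigma^j\gamma)\nabla_j)$ near $1$. On functions, $\nabla_j=t_j\,\partial/\partial t_j$. Thus $\nabla=\sum\nabla_j\,dt_j/t_j$ is an integrable logarithmic connection.

On a connected smooth affinoid, an ideal stable under all derivations is $0$ or $(1)$. Applied to Fitting ideals, this shows that $M[1/t]$ is locally free. The non-free locus of $M^{\vee\vee}$ is $\Gamma$-stable and has codimension at least two. The same principle, on each component of $t=0$, shows that it is empty. **So in (1) we may assume that $M$ is locally free.**

### Tubes

Put $X=T_0$ and $z_j=T_j/X^{p^j}-1$ for $j\ge1$. Then $\Omega^I=\mathcal A^I\times\mathbb T$, where $\mathcal A^I$ is the annulus $v(X)\in I$ and $\mathbb T=\{|1+z_j|=1\}$. For rational $\epsilon>0$ with $(\epsilon+q)\max I<1$, define the *tube*
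$$\Omega^I_\epsilon=\{v(z_j)\ge\epsilon\,v(X)\text{ for all }j\}.$$

Modulo $p$, we have $\varphi_qz_j\equiv z_j^q$, the ideal $(T_j-X^{p^j})$ is $\Gamma$-stable, and $\iota(T_j-X^{p^j})\equiv0$. Under our bound on $I$, the errors are too small to affect the defining inequalities. Hence the tubes are $\Gamma$-stable, and $\iota$ extends to their functions. Also $\Omega_\epsilon^{I/q}$ is the inverse image of $\Omega_\epsilon^I$ under the finite flat surjection $\varphi_q:\Omega^{I/q}\to\Omega^I$. The same holds with strict inequalities.

The map $\iota$ is injective on $\mathcal O(\Omega^I_\epsilon)$. Indeed, a nonzero $\Gamma$-stable ideal contains a power of $t$, and $\iota(t)\neq0$.

A *tube section* of a locally free module $N$ is a $\varphi_q$-invariant section of $N[1/t]$ on $\Omega^{(0,r]}_\epsilon$, for some $\epsilon$ and some small $r$. Its pole order is bounded, by Frobenius invariance.

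We need Berger's description of locally analytic vectors [Be16, Thms. 4.4 and 5.4]. Let $I$ have endpoints among the $\rho_n$, and let $x\in(B^I)^H$ be locally analytic for $\Gamma$. Then there are integers $m,n$ and elements $y_j,x_{\mathbf i}\in\varphi_q^{-m}\iota(\mathcal O(\mathcal A^{I/q^m}))$ such that
$$x=\sum_{\mathbf i}x_{\mathbf i}\prod_{j\ge1}(\varphi^ju-y_j)^{i_j},\qquad v_I(\varphi^ju-y_j)\ge n,\qquad v_I(x_{\mathbf i})+n|\mathbf i|\to\infty. \tag{5}$$

**Lemma 7.** *Let $N$ be locally free. Let $x$ be a $\varphi_q$-invariant section of $(B^I[1/t]\otimes N^I)_I$ that is fixed by $H$ and spans a finite-dimensional representation of $\Gamma$. Then $x=\iota(s)$ for a tube section $s$.*

*Proof.* Replace $N$ by some $t^{-k}N$ to remove the poles. Take $I=[\rho_{l+1},\rho_l]$ with $l$ large. The pairings of $x$ with elements of the dual of $N^I$ are locally analytic. It suffices to show that, for each such pairing $x'$, the element $\varphi_q^m(x')$ comes from $\Omega^{I/q^m}_\epsilon$ for some $\epsilon$ and all large $m$. Then $x$ comes from a tube over a fundamental interval, and its Frobenius translates glue by injectivity of $\iota$.

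Apply (5) and a power of Frobenius, and rename $I$. We get $x'=\sum\iota(g_{\mathbf i}P^{\mathbf i})$ with $g_{\mathbf i},P_j\in\mathcal S^I$, where $v_I(\iota P_j)\ge n$ and $v_I(g_{\mathbf i})+n|\mathbf i|\to\infty$. It remains to arrange that $\varphi_q^mP_j$ has valuation at least $n$ on $\Omega_\epsilon^{I/q^m}$.

For integral $\epsilon$ and large $m$, there is an isometric embedding
$$\kappa:\mathcal O(\Omega^{I/q^m}_\epsilon)\to B^{I/q^m}\langle h_1,\dots,h_{f-1}\rangle,\qquad X\mapsto u,\quad z_j/X^\epsilon\mapsto\iota(z_j/X^\epsilon)+h_j.$$
It satisfies $\kappa(T_j)-\iota(T_j)=u^{p^j+\epsilon}h_j$. For integral $a,b$ with $v(a-b)\ge c$, we have $v([p]a-[p]b)\ge\min(1+c,qc)$. Hence $\kappa(\varphi_q^mT_j)-\varphi_q^m\iota(T_j)$ has valuation at least
$$\min_{i\ge0}\,(i+q^{-i}\epsilon\min I).$$
This tends to infinity with $\epsilon$, independently of $m$. For large $\epsilon$ it follows that $\kappa(\varphi_q^mP_j)-\varphi_q^m\iota(P_j)$ has valuation at least $n$, as required. ∎

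## 6. An extension theorem

The following lemma is a $p$-adic form of the two-constants theorem.

**Lemma 8.** *Let $J$ lie in the interior of $I$, and let $\mathbb D\subset\mathcal A^J$ be a closed disc. There is $\lambda\in(0,1)$ with the following property. Let $g\in\mathcal O(\mathcal A^I)$, and let $\mu(r)=ar+b$ with $a,b\ge0$. If $|g|\le1$ on $\mathbb D$ and $v_r(g)\ge-\mu(r)$ on $I$, then $v_r(g)\ge-\lambda\mu(r)$ on $J$.*

*Proof.* Assume $g\neq0$. The constants $c_i>0$ below depend only on $I,J,\mathbb D$. Let $\mathbb D$ lie on the circle $v(X)=\rho$, and let $g$ have $n$ zeros on that circle.

The function $h(r)=v_r(g)+\mu(r)$ is concave and nonnegative on $I$, and its slope drops by $n$ at $\rho$. Hence $n\le c_1h(\rho)$. Factoring $g$ on the circle gives $0\le v_{\mathbb D}(g)\le v_\rho(g)+c_2n$. Together these give $h(\rho)\ge c_3\mu(\rho)$. By concavity, $h(r)\ge c_4\mu(r)$ on $J$. Take any $\lambda\in(0,1)$ with $\lambda\ge1-c_4$. ∎

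**Theorem 9.** *Let $s$ be a tube section of a locally free module $N$. Suppose that for all large $n$ there is a disc $\mathbb D$ about $\pi_n$ such that $s$ extends to a section of $N[1/t]$ on $\mathbb D\times\mathbb T$. Then $s$ extends to a section of $N[1/t]$ on $\Omega^{(0,r]}$ for some $r$.*

*Proof.* Fix a large $n$ and the corresponding $\mathbb D$. Replace $N$ by some $t^{-k}N$ to remove the poles. Put $J=[\rho_n/q,\rho_n]$ and $I=q^{-1}J\cup J\cup qJ$.

Embed $N^I$ as a summand of a free module. Then $s$ becomes a vector
$$g=\sum_{\mathbf k}g_{\mathbf k}(X)z^{\mathbf k}.$$
It is bounded on $\mathbb D\times\{|z|<1\}$. After scaling, we have $|g_{\mathbf k}|\le1$ on $\mathbb D$ for all $\mathbf k$. Consider the assertion
$$\mathsf P(\epsilon,c):\qquad v_r(g_{\mathbf k})\ge-\epsilon|\mathbf k|r-c\quad\text{for all }\mathbf k\text{ and }r\in I.$$
It says that $g$ converges, with valuation at least $-c$, on the open tube $v(z_j)>\epsilon v(X)$. It holds for the initial $\epsilon$ and some $c\ge0$.

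Take $\lambda$ rational in Lemma 8. Then $\mathsf P(\epsilon,c)$ gives the bounds of $\mathsf P(\lambda\epsilon,\lambda c)$ on $J$. We transport them to the two neighbouring intervals. Frobenius invariance reads
$$g|_{J/q}=P\,\varphi_q^*(g|_J),\qquad\varphi_q^*(g|_{qJ})=Q\,g|_J,$$
with fixed matrices $P$ over $\mathcal S^{J/q}$ and $Q$ over $\mathcal S^J$. The first identity extends $g$ to the larger tube over $J/q$. The normalized trace along $\varphi_q$ of the second extends it over $qJ$, and that identity persists by analytic continuation. In both cases the bound worsens by at most a constant $c_0\ge0$ depending only on $P,Q$. Hence
$$\mathsf P(\epsilon,c)\ \Longrightarrow\ \mathsf P(\lambda\epsilon,\lambda c+c_0).$$

Iterating gives $\mathsf P(0,c_0/(1-\lambda))$. Since $J$ lies in the interior of $I$, we can write $g=\sum_ic_i(z)X^i$ on $\mathcal A^J$ as a convergent series with coefficients in the Banach space $\mathcal B=\mathcal O_F[[z]][1/p]$.

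The ring $\mathcal O(\mathbb T)$ embeds isometrically in $\mathcal B$. Let $\ell$ be a continuous functional on $\mathcal B$ vanishing on it. By hypothesis, $\sum\ell(c_i)X^i$ vanishes on $\mathbb D$, so all $\ell(c_i)$ vanish. By Hahn–Banach, the $c_i$ have entries in $\mathcal O(\mathbb T)$. Thus $s$ extends to $\Omega^J$, and by Frobenius to all smaller radii. ∎

## 7. Proof of Theorem C

Put $a=\log\chi$ and $b=\log\chi+\log\sigma\chi$. Since $H^2(G_F,F)=0$, there is a continuous representation $V_0$ with basis $e_1,e_2,e_3$ and matrices
$$\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix}.$$
We first show that (1) is impossible for $V_0$, for every choice of $c$. Suppose that a locally free $M$ satisfies it.

By Lemma 7, the vectors $e_1,e_2,e_2^*,e_3^*$ give tube sections $m_1,m_2$ of $M$ and $m_2^*,m_3^*$ of $M^\vee$. By injectivity of $\iota$, they have the same pairings and $\Gamma$-actions as these vectors. With $\alpha=dt_0/t_0$ and $\beta=dt_0/t_0+dt_1/t_1$, we get
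$$\nabla m_1=0,\quad\nabla m_2=\alpha\,m_1,\quad\nabla m_3^*=0,\quad\nabla m_2^*=-\beta\,m_3^*. \tag{6}$$

### Step 1. Monodromy along $X=\pi_n$

Let $n$ be large. Work over $F(\pi_n)$, and put $\Delta=\{X=\pi_n\}$. Near $\Delta$ we use the coordinates $t_0,T_1,\dots,T_{f-1}$.

Choose a meromorphic section $m_3$ on the tube with $m_3^*(m_3)=1$ and $m_2^*(m_3)=0$. Near a general point of $\Delta$ in the tube, $m_1,m_2,m_3$ is a basis of $M[1/t_0]$. By (6),
$$\nabla_0m_1=0,\qquad\nabla_0m_2=m_1,\qquad\nabla_0m_3=m_2+xm_1. \tag{7}$$
After shrinking and adding a multiple of $m_1$ to $m_3$, we may take $x$ independent of $t_0$. So the residue of $\nabla_0$ on $M|_\Delta$ has integer eigenvalues near this point. Its characteristic polynomial is killed by the other $\nabla_j$, so it is constant on $\Delta$.

Shearing along generalized eigenspaces gives a lattice in $M[1/t_0]$ with nilpotent residue $\Theta_0$ on all of $\Delta$. For a small disc $\mathbb D$ about $\pi_n$, this lattice is the pullback of a bundle on $\Delta$, since close idempotents are conjugate. Write $\nabla_0=t_0\partial_{t_0}+\sum\Theta_it_0^i$, and solve
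$$G_0=1,\qquad(i+\operatorname{ad}\Theta_0)G_i=-\sum_{l<i}\Theta_{i-l}G_l.$$
Since $(\operatorname{ad}\Theta_0)^5=0$, we have $\|G_i\|\le c_1^i|i!|^{-5}$ for a constant $c_1$. So $\sum G_it_0^i$ converges and is invertible after shrinking $\mathbb D$. In this gauge,
$$\nabla_0=t_0\partial_{t_0}+\mathcal N\quad\text{on all of }\mathbb D\times\mathbb T,$$
with $\mathcal N$ nilpotent and independent of $t_0$.

A meromorphic section killed by a power of $\nabla_0$ is independent of $t_0$ in this gauge, so $\mathcal N$ acts on it as $\nabla_0$ does. Thus (7) and analytic continuation give, on the part of the tube over $\mathbb D$,
$$\mathcal Nm_1=0,\qquad\mathcal Nm_2=m_1,\qquad\mathcal N^2=m_1\otimes m_3^*. \tag{8}$$

### Step 2. The module $M[1/t]$ is unipotent up to a twist

By (8) and Theorem 9, $m_1\otimes m_3^*$ extends to an endomorphism $\nu$ of $M[1/t]$. It commutes with $\varphi_q$ and $\Gamma$, has rank one, and has square zero. Let $L_1,L_2,L_3$ be the graded pieces of
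$$0\subset\operatorname{im}\nu\subset\ker\nu\subset M[1/t].$$
Each is obtained by inverting $t$ in a locally free $(\varphi_q,\Gamma)$-module of rank one: intersect the filtration with $M$ and take reflexive hulls. A nonzero horizontal section of a line bundle has no zeros outside $t=0$.

The map $\nu$ identifies $L_3$ with $L_1$. The rule $m_2\mapsto m_1$ is a horizontal tube section of $\operatorname{Hom}(L_2,L_1)$. By (8), $\mathcal N$ extends it over $\mathbb D\times\mathbb T$. By Theorem 9 it extends to an isomorphism $L_2\simeq L_1$.

Fix $I$ near $0$ containing $\rho_l/p$ and $\rho_{l+1}/p$ in its interior. Over $\mathcal S^I[1/t]$, the module $M\otimes L_1^{-1}$ now has a basis $n_1,n_2,n_3$, lifting these trivializations, with
$$\nabla n_1=0,\qquad\nabla n_2=\omega\,n_1,\qquad\nabla n_3=\omega'n_2+\omega''n_1.$$
By integrability, $\omega$ and $\omega'$ are closed and **$\omega\wedge\omega'$ is exact**. Comparison with (6) shows that $\omega-\alpha$ and $\omega'-\beta$ are exact on the tube.

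### Step 3. A period obstruction

A closed form $\sum g_j\,dt_j/t_j$ over $\mathcal S^I[1/t]$ is logarithmic up to an exact form. Indeed, suppose its coefficients have poles of order at most $k\ge1$ along a component of $t_j=0$. Choose $g$ with the same polar part as $g_j$ there and no other poles. Adding $dg/k$ lowers the order.

The residues of a closed logarithmic form are constant on each component, and every component meets the tube. Hence each of $\omega-\alpha$ and $\omega'-\beta$ is the sum of a holomorphic form and an exact form.

Let $r\in I$ be a radius at which $t$ has no zeros. For a form $\theta=\sum h_j\,dT_j/T_j$, let $P_j(\theta)$ be the constant term of the Laurent expansion of $h_j$ at radius $r$. It vanishes on exact forms. On holomorphic forms it is independent of $r$. Let $n(r)$ count the zeros of $\log_{\rm LT}$ of valuation greater than $r$, including $0$. For some constants $c_i$,
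$$(P_0,P_1)(\omega)=(n(r)+c_1,\ c_2),\qquad(P_0,P_1)(\omega')=(n(r)+c_3,\ n(pr)+c_4).$$

For a closed form, the coefficient vector of $T^{\mathbf m}$, with $\mathbf m\ne0$, is proportional to $\mathbf m$. So only constant terms contribute to the constant term of a wedge product of two closed forms. Since $\omega\wedge\omega'$ is exact,
$$(n(r)+c_1)(n(pr)+c_4)=c_2\,(n(r)+c_3).$$
At $r=\rho_l/p$ the function $n(pr)$ jumps, while $n(r)=q^l$ is locally constant because $f\ge2$. Hence $c_1=-q^l$. At $r=\rho_{l+1}/p$ we get $c_1=-q^{l+1}$. This is a contradiction.

### Step 4. An irreducible example

We modify the bundle $\mathcal O\otimes_FV_0$ on the Fargues–Fontaine curve over $F$ at the zero $\infty_1$ of $\iota(t_1)$. This does not affect (1).

The group $H^1(G_F,\mathbf B_{\rm dR}^+)=H^1(G_F,\mathbf B_{\rm dR})$ is the line spanned by $\log\chi_{\rm cyc}$, by Tate's computation of $H^*(G_F,C(i))$ [Ta]. For $0<j<f$, the class $\log\sigma^j\chi$ vanishes there, because $\iota(t_j)$ is a period of $\sigma^j\chi$ that is a unit of $\mathbf B^+_{\rm dR}$. So $\log\chi$ spans the line.

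The completed local ring at $\infty_1$ is $\mathbf B_{\rm dR}^+$, with $F$ embedded by $\sigma^{-1}$. At this point $a$ is therefore a coboundary, and $\log\sigma\chi$ spans $H^1$. Choose $x$ so that $e_1^*+xe_2^*$ is invariant modulo $e_3^*$. The obstruction to an invariant lift lies in this $H^1$. We kill it by adding a multiple of $\log\sigma\chi$ to $c$. This gives an invariant functional $\psi$ on the completed stalk with $\psi(e_1)=1$.

Let $\mathcal E$ be the modification defined by the invariant lattice
$$t^2\mathbf B_{\rm dR}^+e_1\oplus t^{-1}\ker\psi .$$
It has degree $0$. Away from $t=0$, equivariant bundles form an abelian category in which the objects of rank one are simple [FF, §10.1]. The extensions $a$ and $b$ remain non-split there, since both are nonzero in $H^1(G_F,\mathbf B_{\rm dR})$ at the zero of $\iota(t_0)$.

So the only proper nonzero invariant subbundles of $\mathcal E$ are those generically spanned by $e_1$ and by $e_1,e_2$. Their degrees are $-2$ and $-1$. The Harder–Narasimhan filtration is invariant, so $\mathcal E$ is semistable. Hence $\mathcal E=\mathcal O\otimes_FV$ for a representation $V$, and $V$ is irreducible. By Steps 1–3, it does not satisfy (1).

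### Step 5. Failure of fullness

Put $y=T_1/T_0^p$. The elements $\varphi_q(y)/y^q$, $\gamma(y)/y$ and $\iota(y)$ all differ from $1$ by topologically nilpotent elements. They therefore have canonical $(q-1)$-th roots. So $\mathcal S\cdot y^{1/(q-1)}$ is a $(\varphi_q,\Gamma)$-module of rank one whose associated bundle is trivial.

A nonzero invariant section would give $g\in\mathcal S^I$ with $g^{q-1}y$ a nonzero constant. Comparing leading monomials shows that this is impossible. Hence the functor is not full. ∎
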